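\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\br}{\bar\rho}
\newcommand{\tr}{\tilde\rho}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ninf}[1]{\|#1\|_{\infty,\gamma}}
\newcommand{\ul}{{\rm ul}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\su}{\mathsf u}
\newcommand{\sm}{\mathsf m}

\begin{document}

\title{\bf Asymptotic Stability of Crystals for the Vlasov--Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
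\maketitle

\begin{abstract}
The Vlasov--Boltzmann equation describes particles which collide as hard spheres and interact through a smooth finite range potential. At low temperature it can have stationary solutions which are periodic in all three directions and represent a solid. We prove that every such crystal whose free energy satisfies the phonon stability condition is asymptotically stable in $\R^3$ under small localized perturbations. The size of the potential and the Knudsen number are arbitrary, and no symmetry is assumed. We verify the condition for face-centred cubic crystals of a radial repulsive potential.
\end{abstract}

Keywords: {\it Vlasov, Boltzmann, crystal, Goldstone modes, stability}

\section{Introduction and Notation.}

A kinetic description of changes of phase is obtained by adding a self-consistent force to a collisional equation. Models of this type go back to \cite{dS,Gr} for condensation, and kinetic equations have also been proposed for the solid phase \cite{KDEP,BB}. We study the simplest of these models, the Vlasov--Boltzmann equation for a distribution $f(t,x,v)\ge0$ on $\R^3\times\R^3$:
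\begin{equation}\label{VB}
\cT f:=\partial_tf+v\cdot\nabla_xf-\nabla\Phi\cdot\nabla_vf=Q(f,f),\qquad \Phi=U*\rho,\quad \rho=\int f\,dv .
\end{equation}
The potential $U\in C_c^\infty(\R^3)$ is even, and $Q=Q^+-Q^-$ is the hard sphere operator
\[
Q(f_1,f_2)=\frac1{\rm Kn}\int_{\R^3\times S^2}|(v-v_1)\cdot\omega|\,\big[f_1(v_1')f_2(v')-f_1(v_1)f_2(v)\big]\,dv_1d\omega ,
\]
where $v',v_1'$ are the velocities after the collision and ${\rm Kn}>0$ is arbitrary. We work at unit temperature, with $M=(2\pi)^{-3/2}e^{-|v|^2/2}$. A potential $V$ at temperature $\beta^{-1}$ corresponds, after rescaling $t$ and $v$, to $U=\beta V$.

The function $\br(x)M(v)$ is a stationary solution when
\begin{equation}\label{EL}
\log\br+\bar\Phi=\bar\mu,\qquad \bar\Phi=U*\br ,
\end{equation}
for a constant $\bar\mu$. This is the equation of the Kirkwood--Monroe theory of freezing \cite{KM}, which is used today for the cluster crystals of soft particles \cite{MGKNL,NL}. We call {\it crystal} a smooth positive solution of \eqref{EL} which is periodic under a lattice $\Lambda=\mathbb Ze_1+\mathbb Ze_2+\mathbb Ze_3$ and whose derivatives $\partial_1\br,\partial_2\br,\partial_3\br$ are linearly independent.

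The {\it excess free energy} of a density $\rho=\br+g$, with $g\in L^2$, is
\[
\cF(\rho)=\int\Big(\rho\log\frac\rho\br-g\Big)dx+\frac12(g,U*g).
\]
Formally, $\cF(\rho)+\iint f\log(f/\rho M)$ decreases along \eqref{VB}. One therefore expects a crystal which locally minimizes $\cF$ to be dynamically stable. We know of no kinetic equation for which this has been proved in infinite volume, and the purpose of this paper is to prove it for \eqref{VB}.

The second variation of $\cF$ at $\br$ is the operator
\[
Ag=\frac g\br+U*g .
\]
It cannot be coercive on $L^2$. Indeed $A\nabla\br=0$, and a displacement $w(x)$ of the crystal, which gives $g=-\dv(\br w)$, costs only an elastic energy of order $\|\nabla w\|^2$. For a pair $y=(w,r)\in H^4(\R^3;\R^3)\times L^2(\R^3)$ we set
\[
\tn y^2=\|\nabla w\|_{H^3}^2+\|r\|^2 .
\]
We say that the crystal is {\it stable} if there is $\lambda>0$ such that every $g\in L^2$ has a decomposition with
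\begin{equation}\label{S}
g=r-\dv(\br w),\qquad (g,Ag)\ge\lambda\,\tn{(w,r)}^2 .
\end{equation}
This is a static condition, in which the collisions play no role. It follows from the usual phonon condition on the Bloch spectrum of $A$ (Lemma \ref{bloch}).

We measure the distance from the crystal modulo displacements:
\[
d(\rho)=\inf\big\{\tn{(w,r_w)}:\ w\in H^4,\ \|\nabla w\|_\infty\le\tfrac12\big\},\qquad r_w=\rho(x+w)\det(I+\nabla w)-\br ,
\]
\[
\cE(f)=d(\rho)^2+\iint\frac{(f-\rho M)^2}{M}\,dxdv .
\]

Throughout, $(\cdot,\cdot)$ and $\|\cdot\|$ are the inner product and the norm of $L^2$, in $x$ or in $(x,v)$. We write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\ninf u=\sup\langle v\rangle^\gamma|u|$, and we call $L^\infty_\gamma$ the corresponding space. The norm $\|u\|_\ul$ is the supremum of the $L^2$ norms over unit balls in $x$, all velocities being included. For a function $p(x)$ we put $p_{xx'}=p(x)-p(x')$ and
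\[
[p]=\|\nabla(1-\Delta)^{-1/2}p\|=\|\nabla p\|_{H^{-1}}\le\|\nabla p\| .
\]
The letters $C$ and $\kappa$ denote large and small positive constants depending only on $U,\br,\gamma$ and ${\rm Kn}$. We write
\[
f=\br M+\sqrt{\br M}\,u ,
\]
and by a solution we mean one for which $\ninf u$ is locally bounded in time and \eqref{VB} holds along the characteristics.

\begin{theorem}\label{main}
Let $\br$ be a stable crystal and $\gamma\ge2$. There are $\e_0,C>0$ with the following property. Assume that $f_0\ge0$, $u_0\in L^2$, $\nabla_{x,v}u_0\in L^\infty_\gamma$ and
\[
\e:=\ninf{u_0}+\cE(f_0)^{1/2}\le\e_0 .
\]
Then:
\begin{enumerate}
\item Equation \eqref{VB} has a unique global solution with datum $f_0$. It is non negative, and
\begin{equation}\label{stab}
\sup_{t\ge0}\Big(\ninf{u(t)}+\cE(f(t))^{1/2}\Big)\le C\e .
\end{equation}
\item The solution converges to the crystal:
\begin{equation}\label{decay}
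\int_0^\infty\ninf{u(t)}^4\,dt\le C\e^4,\qquad \lim_{t\to\infty}\ninf{u(t)}=0 .
\end{equation}
\end{enumerate}
\end{theorem}

Taking $w=0$ shows that $\cE(f)\le C\|u\|^2$. Hence the theorem covers Lipschitz data as above which are small in $L^2\cap L^\infty_\gamma$. The gradient of $u_0$ need not be small, and it serves only for the local theory. The limit is the original crystal and not a translate of it. The first bound in \eqref{decay} expresses a decay like $t^{-1/4}$ in the mean. We do not prove a rate which is pointwise in time, nor instability when \eqref{S} fails.

The next theorem shows that the hypothesis can be met. It is deduced in Section 5 from a general criterion at zero temperature.

\begin{theorem}\label{example}
There is a radial, non negative, radially non increasing $V\in C_c^\infty(\R^3)$ such that, for all large $\beta$, the potential $U=\beta V$ has a stable crystal with face-centred cubic lattice.
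\end{theorem}

There are two main difficulties in Theorem \ref{main}. The first is that the spectrum of $A$ reaches zero through three bands of Goldstone modes. The free energy controls $\nabla w$ but not $\|\rho-\br\|$, so the nonlinear terms of the equation for $u$ cannot be bounded by the energy and the dissipation. The second is that the force is large. It is then not known how to bound derivatives of $f$ uniformly in time \cite{EGM2}. This rules out the usual treatment of periodic patterns, in which a phase is inserted in the evolution equation at the price of a derivative.

We keep the displacement out of the evolution equation altogether. We expand $f$ around $nM$, where $n=e^{\bar\mu-\Phi}$ is the Boltzmann factor of the {\it actual} potential at time $t$. The new perturbation $h$ does not see translations of the crystal. Its equation contains the large term $\partial_t\Phi$, which in the hydrodynamic equations is combined with $b\cdot\nabla\Phi$, where $b$ is the velocity field. By Galilean invariance this sum involves, to first order, only differences of $b$ (Lemma \ref{comm}), and these are dissipated. The displacement enters only through two static inequalities, proved in Lagrangian coordinates. The first gives the coercivity of $\cF$ (Theorem \ref{coer}). The second bounds $\Phi-\bar\Phi$ by the energy and the dissipation (Theorem \ref{rigid}), and is obtained by taking differences along the lattice.

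The closest results for kinetic equations concern one-dimensional fronts of a binary mixture, under symmetric perturbations. Esposito, Guo and Marra proved asymptotic stability for Fokker--Planck collisions \cite{EGM1}, and stability without convergence for Boltzmann collisions \cite{EGM2}. There $A$ has a spectral gap above a one-dimensional kernel, which the symmetry removes. From \cite{EGM1} we take the use of the second variation as an energy and the estimate of the hydrodynamic part through the chemical potential. Kim \cite{Kim} proved the stability of the Maxwellian in a periodic box with a large {\it given} potential, where there are no Goldstone modes. Our pointwise estimate follows the $L^2$--$L^\infty$ method of \cite{Guo2,EGM2,Kim}, and our moment estimates follow \cite{Guo1,DMS}. The hydrodynamics of crystals was derived formally in \cite{MPP,KDEP}.

Outside kinetic theory, the stability of periodic waves is well developed for parabolic systems; see \cite{JNRZ}, and \cite{RW} for patterns in two and three dimensions with conservation laws. These works obtain pointwise decay rates from spectral assumptions on the linearized evolution and from parabolic smoothing, neither of which is available here. Our distance $d$ is a version of the space-modulated distance of \cite{JNRZ}. A modulated energy which controls only the derivative of the phase is used in \cite{BdR} for the Korteweg--de Vries equation. For infinite Schr\"odinger--Poisson crystals, linear stability is proved in \cite{KK} from the positivity of the Bloch operators.

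Section 2 contains the static estimates. In Section 3 we introduce $h$ and control its hydrodynamic part. Section 4 contains the energy and pointwise estimates and the proof of Theorem \ref{main}. Theorem \ref{example} is proved in Section 5.

\section{Coercivity of $L$ and of the Free Energy.}

We first recall the properties of the collision operator. Let
\[
\Gamma^\pm(g_1,g_2)=M^{-1/2}Q^\pm(\sqrt Mg_1,\sqrt Mg_2),\qquad \Gamma=\Gamma^+-\Gamma^-,
\]
\[
Lg=-\Gamma(\sqrt M,g)-\Gamma(g,\sqrt M)=\nu g-Kg .
\]
Let $P$ be the orthogonal projection of $L^2_v$ on the span of $\sqrt M$, $v\sqrt M$ and $|v|^2\sqrt M$. We write $|g|_2$ for the norm of $L^2_v$, $|g|_\nu=|\sqrt\nu g|_2$ and $\|g\|_\nu=\|\sqrt\nu g\|$. The following facts are classical; see \cite[Ch.~3]{Gl} and \cite{Guo2}.

\begin{lemma}\label{coll}
We have $\kappa\langle v\rangle\le\nu\le C\langle v\rangle$. The operator $L$ is symmetric, $LP=0$, $P\Gamma(g,g)=0$, and $\int gLg\,dv\ge\kappa|(I-P)g|_\nu^2$. The operator $K$ is bounded on $L^2_v$ and has a kernel $k$. For every $\gamma\ge0$ the function $k_\gamma(v,v')=\langle v\rangle^\gamma\langle v'\rangle^{-\gamma}|k(v,v')|$ satisfies
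\begin{equation}\label{kernel}
k_\gamma(v,v')\le\frac{Ce^{-|v-v'|^2/10}}{|v-v'|},\qquad \int k_\gamma(v,v')\,dv'\le\frac C{\langle v\rangle}.
\end{equation}
Moreover,
\begin{equation}\label{gamma}
|\nu^{-1/2}\Gamma^\pm(g,g)|_2\le C|g|_2|g|_\nu,\qquad \ninf{\nu^{-1}\Gamma^\pm(g_1,g_2)}\le C\ninf{g_1}\ninf{g_2}.
\end{equation}
\end{lemma}

We shall often use two consequences of Plancherel's theorem. For each $\ell>0$,
\begin{equation}\label{diff}
\iint_{|x-x'|\le\ell}|p_{xx'}|^2\,dxdx'\le C_\ell[p]^2 ,
\end{equation}
and, separating low and high frequencies, every $p\in L^2$ splits as
\begin{equation}\label{split}
p=p_1+p_2,\qquad \|p_1\|_{L^6}+\|\nabla p_1\|+\|p_2\|\le C[p].
\end{equation}

We turn to the operator $A$. On periodic functions define $A_kp=e^{-ik\cdot x}A(e^{ik\cdot x}p)$.

\begin{lemma}\label{bloch}
Suppose that the kernel of $A_0$ is spanned by the $\partial_j\br$, and that $A_k\ge\kappa|k|^2$ for $k$ in the Brillouin zone $B$. Then the crystal is stable.
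\end{lemma}

\begin{proof}
Write $g=\int_Be^{ik\cdot x}p_k\,dk$ with $p_k$ periodic. Decompose $p_k=-\hat w(k)\cdot\nabla\br+q_k$ with $q_k\perp\ker A_0$. By hypothesis $|k|^2(|\hat w|^2+\|q_k\|^2)\le C(p_k,A_kp_k)$, the norms being taken on a cell.

The operator $A_0\ge0$ is a compact perturbation of $1/\br$. Hence, for small $k$, $A_k$ is uniformly coercive on $(\ker A_0)^\perp$. For a fixed vector $e$, the function $k\mapsto(e\cdot\nabla\br,A_k\,e\cdot\nabla\br)$ is smooth, non negative and zero at $k=0$, so it is $O(|k|^2|e|^2)$. For small $k$ we obtain
\[
\|q_k\|^2\le C(q_k,A_kq_k)\le C(p_k,A_kp_k)+C|k|^2|\hat w|^2 .
\]
Thus $|k|^2|\hat w|^2+\|q_k\|^2\le C(p_k,A_kp_k)$ on all of $B$. Take $w=\int_Be^{ik\cdot x}\hat w\,dk$. Then $r=g+\dv(\br w)=\int_Be^{ik\cdot x}q_k\,dk+\br\dv w$, and \eqref{S} follows from Parseval's identity because $B$ is bounded.
\end{proof}

Let $\cC$ be the Voronoi cell of $\Lambda$ at the origin. Since the $\partial_j\br$ are independent, Poincar\'e's inequality on each cell gives $\|\xi\|\le C(\|\xi\cdot\nabla\br\|+\|\nabla\xi\|)$. Therefore
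\begin{equation}\label{scalar}
(\!(\xi,\xi')\!)=(\nabla\xi,\nabla\xi')_{H^3}+\big(\dv(\br\xi),\dv(\br\xi')\big)
\end{equation}
is equivalent to the inner product of $H^4$. We also recall that, in three dimensions, $\|w\|_{W^{2,\infty}}\le C\|\nabla w\|_{H^3}$ for $w\in H^4$.

If $\|\nabla w\|_\infty\le\frac12$, then $X={\rm id}+w$ is a diffeomorphism. The pull-back $X^*\sigma=(\sigma\circ X)\det\nabla X$ and its inverse $X_*$ are uniformly bounded on $L^2$. In particular $d$ is Lipschitz on $\br+L^2$. For $y=(w,r)\in H^4\times L^2$ with $\|\nabla w\|_\infty\le\frac12$ and $|r|\le\br/2$ we put
\[
\tr=\br+r,\qquad \rho=X_*\tr,\qquad \cH(y)=\cF(\rho).
\]
To each density $\rho$ we associate
\[
n=e^{\bar\mu-\Phi},\qquad a=\frac\rho n-1 .
\]
Thus $\log(1+a)=\log\rho+\Phi-\bar\mu$ is the excess chemical potential. In double integrals a prime on a function means evaluation at $x'$, and $U$ and its derivatives are evaluated at $x-x'$ unless stated otherwise.

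\begin{lemma}\label{var}
The functional $\cH$ is invariant under lattice translations. For $(\xi,q)\in H^4\times(L^2\cap L^\infty)$ and $\zeta=\xi\circ X^{-1}$,
\begin{equation}\label{first}
\cH'(y)[\xi,q]=\int q\,\log(1+a)\circ X\,dx-\int a\dv(n\zeta)\,dx .
\end{equation}
The second variation at zero is
\begin{align}
\cB(y)={}&\int\Big(\frac{r^2}\br-2r\dv w+\br\operatorname{tr}(\nabla w\nabla w)\Big)dx\nonumber\\
&+\iint\Big(Urr'+2\nabla U\cdot w_{xx'}\,r\br'+\tfrac12\nabla^2U[w_{xx'},w_{xx'}]\,\br\br'\Big)dxdx' .\label{B}
\end{align}
It equals $(g,Ag)$ with $g=r-\dv(\br w)$. Finally, if $y_0=(w_0,r_0)$ is in the domain of $\cH$ and $r$ is bounded,
\begin{equation}\label{second}
\big|\cH''(y_0)[y,y]-\cB(y)\big|\le C\big(\|\nabla w_0\|_\infty+\|r_0\|_\infty\big)\tn y^2 .
\end{equation}
\end{lemma}

\begin{proof}
For compactly supported $y$, equation \eqref{EL} and a change of variables give
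\begin{align*}
\cH(y)={}&\cF(\tr)-\int\big(\tr\log\det\nabla X-\br\dv w\big)dx\\
&+\frac12\iint\Big(\big[U(X_{xx'})-U\big]\tr\tr'-\nabla U\cdot w_{xx'}\,\br\br'\Big)dxdx' .
\end{align*}
Here we have inserted the terms containing $\br\dv w$ and $\br\br'$, whose sum is $\int\dv(\br w)=0$. Every integrand is at least quadratic in $r$, $\nabla w$ and $w_{xx'}$, and $|x-x'|$ is bounded on the support of the double integral. By \eqref{diff} and density the formula holds for all $y$.

Differentiation in $r$ gives the first term of \eqref{first}. Differentiation in $w$, with $\xi$ compactly supported, gives
\[
-\int\rho\dv\zeta+\int\rho\,\zeta\cdot\nabla\Phi=-\int\frac\rho n\dv(n\zeta)=-\int a\dv(n\zeta),
\]
and this extends to $\xi\in H^4$ by density. A second differentiation shows that $\cH''(y_0)[y,y]$ is given by \eqref{B}, with $\br$, $\nabla w$ and $x-x'$ replaced by $\tr_0$, $(\nabla X_0)^{-1}\nabla w$ and $(X_0)_{xx'}$. This proves \eqref{B} and \eqref{second}.

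For smooth compactly supported $y$, the density associated with $sy$ is $\br+sg+O(s^2)$. Hence $\cB(y)=(g,Ag)$, and the general case follows by density.
\end{proof}

We call a pair $y=(w,r)$ {\it reduced} if
\begin{equation}\label{reduced}
(\nabla w,\nabla\xi)_{H^3}+\big(r,\dv(\br\xi)\big)=0\qquad\text{for all }\xi\in H^4 .
\end{equation}
Reduced pairs form a linear space which is invariant under lattice translations. A reduced pair minimizes $\tn\cdot$ among the pairs $(w+\xi,r+\dv(\br\xi))$, which are those representing the same $g$. So, for a stable crystal,
\begin{equation}\label{gap}
\cB(y)\ge\lambda\tn y^2\qquad\text{for all reduced }y .
\end{equation}
In the rest of this section the crystal is stable, $\e_1$ is a sufficiently small constant, and
\begin{equation}\label{near}
\rho-\br\in L^2,\qquad \|\rho-\br\|_\infty+d(\rho)\le\e_1 .
\end{equation}

\begin{lemma}\label{gauge}
There is $w\in H^4$ such that $y=(w,r_w)$ is reduced and
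\[
d(\rho)\le\tn y\le Cd(\rho),\qquad \|\nabla w\|_\infty+\|r_w\|_\infty\le C\e_1 .
\]
\end{lemma}

\begin{proof}
Write $d=d(\rho)$. If $d=0$, then $\rho=\br$ and we take $w=0$. Otherwise choose $w_0$ with $\tn{(w_0,r_{w_0})}\le2d$. We look for $w=w_0+z$ with $\|z\|_{H^4}\le C_1d$. For all such $w$ we have $\|w\|_{W^{2,\infty}}+\|r_w\|_\infty\le C\e_1$.

Along a segment $X_\theta=X+\theta z$ one has, in the sense of distributions,
\begin{equation}\label{lie}
\partial_\theta X_\theta^*\rho=\dv\big((X_\theta^*\rho)(\nabla X_\theta)^{-1}z\big),\qquad
\partial_\theta(X_\theta)_*\br=-(X_\theta)_*\dv\big(\br(\nabla X_\theta)^{-1}z\big).
\end{equation}
Let $\mathfrak e(z)=r_{w_0+z}-r_{w_0}-\dv(\br z)$. Then $\mathfrak e(0)=0$, and the first identity gives
\[
\|\mathfrak e(z_1)-\mathfrak e(z_2)\|_{H^{-1}}\le C\e_1\|z_1-z_2\| .
\]
Condition \eqref{reduced} reads
\[
(\!(z,\xi)\!)=-(\nabla w_0,\nabla\xi)_{H^3}-\big(r_{w_0},\dv(\br\xi)\big)-\big(\mathfrak e(z),\dv(\br\xi)\big).
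\]
The first two terms on the right are bounded by $Cd\|\xi\|_{H^4}$, with $C$ independent of $C_1$. Taking $C_1$ large and then $\e_1$ small, we solve this equation by contraction in the ball $\|z\|_{H^4}\le C_1d$.

Finally, $r_w=X^*(\rho-X_*\br)$. By the second identity in \eqref{lie}, $\|X_*\br-(X_0)_*\br\|\le C\|z\|_{H^1}$. Hence $\|r_w\|\le Cd$.
\end{proof}

\begin{theorem}\label{coer}
Under \eqref{near},
\[
\kappa\,d(\rho)^2\le\cF(\rho)\le C\,d(\rho)^2,\qquad \|a\|+\|\Phi-\bar\Phi\|_\infty\le C\,d(\rho).
\]
\end{theorem}

\begin{proof}
Take $y=(w,r)$ from Lemma \ref{gauge}. Since $\cH(0)=0$ and $\cH'(0)=0$, Taylor's formula and \eqref{second} give $\cF(\rho)=\frac12\cB(y)+O(\e_1\tn y^2)$. The first claim follows from \eqref{gap}. Next,
\begin{gather}
\Phi\circ X(x)=\int U(X_{xx'})\,\tr(x')\,dx',\label{PhiX}\\
\log(1+a)\circ X=\log(\tr/\br)-\log\det\nabla X+\Phi\circ X-\bar\Phi .\nonumber
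\end{gather}
By \eqref{diff}, the right hand side of the second line has $L^2$ norm at most $C\tn y$. Finally, the formula $\Phi(x)=\int U(x-X(x'))\tr(x')dx'$ gives
\begin{equation}\label{Phisup}
\|\Phi-\bar\Phi\|_\infty\le C\big(\|w\|_\infty+\|r\|_\ul\big)\le C\tn y .
\end{equation}
\end{proof}

A uniform change of chemical potential and temperature produces, to first order, an $a$ of the form $\alpha+c(\frac32+\Phi)$ with $\alpha$ and $c$ constant. The collisions will control only the variations of $\alpha$ and $c$. The next theorem shows that this is enough.

\begin{theorem}\label{rigid}
Assume \eqref{near} and $a=\alpha+c(\frac32+\Phi)$, where $\alpha,c\in L^2$ and $\|c\|_\infty\le\e_1$. Then
\[
\|\Phi-\bar\Phi\|_\infty^2\le C\,d(\rho)\big([\alpha]+[c]\big).
\]
\end{theorem}

\begin{proof}
Take $y=(w,r)$ from Lemma \ref{gauge}. Let $\tau$ be the translation by one of the vectors $e_i$, and put $D=\tau-1$, with adjoint $D^*=\tau^{-1}-1$. The pair $Dy$ is reduced. By translation invariance, \eqref{second} and \eqref{gap},
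\begin{equation}\label{mono}
\cH'(y)[D^*Dy]=\big(\cH'(\tau y)-\cH'(y)\big)[Dy]\ge(\lambda-C\e_1)\tn{Dy}^2 .
\end{equation}
We now bound the left hand side from above, using \eqref{first} with $\xi=D^*Dw$ and $q=D^*Dr$. We need three estimates:
\[
\|D(p\circ X)\|\le C[p],\qquad \|D(\Phi\circ X)\|\le C\tn{Dy},\qquad \|\zeta\|_{H^1}\le C\|\xi\|_{H^1}\le C\|\nabla Dw\| .
\]
The first follows from \eqref{split}. The second holds because $\tau(\Phi\circ X)$ is given by \eqref{PhiX} with $y$ replaced by $\tau y$. The third uses $\|D^*p\|\le C\|\nabla p\|$ for the $L^2$ part of the norm.

Put $S=[\alpha]+[c]+\e_1\tn{Dy}$. Then $\|D(a\circ X)\|\le CS$, and the first term of \eqref{first} satisfies
\[
\Big|\int Dr\;D\big(\log(1+a)\circ X\big)\Big|\le CS\,\tn{Dy}.
\]
For the second term, the relation $\nabla n=-n\nabla\Phi$ gives
\[
\int a\dv(n\zeta)=\int\alpha\dv(n\zeta)+\int c\dv\big(n(\tfrac52+\Phi)\zeta\big)-\int cn\dv\zeta .
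\]
The first two integrals are bounded by $C([\alpha]+[c])\|\zeta\|_{H^1}$. In the third we change variables and move $D^*$ to the other factor:
\[
\int cn\dv\zeta=\int\operatorname{tr}\Big(D\big\{(cn)\circ X\;\operatorname{adj}\nabla X\big\}\,\nabla Dw\Big)dx .
\]
Here $\operatorname{adj}$ denotes the adjugate matrix. Since $n\circ X=e^{\bar\mu-\Phi\circ X}$ and $\|c\|_\infty\le\e_1$, this is also bounded by $CS\tn{Dy}$. Comparing with \eqref{mono}, we obtain for small $\e_1$
\begin{equation}\label{Dy}
\tn{Dy}\le C\big([\alpha]+[c]\big).
\end{equation}

For $R\in\Lambda$ let $s_R^2=\|\nabla w\|^2_{H^3(R+\cC)}+\|r\|^2_{L^2(R+\cC)}$. Then $\|s\|_{\ell^2}\le Cd(\rho)$ and $\|Ds\|_{\ell^2}\le\tn{Dy}$. The Sobolev inequality on $\mathbb Z^3$ and \eqref{Dy}, for $i=1,2,3$, give $\|s\|_{\ell^6}\le C([\alpha]+[c])$. By the Gagliardo--Nirenberg inequality,
\[
\|w\|_\infty^2\le C\|w\|_{L^6}\|\nabla w\|_{L^6}\le C\|s\|_{\ell^2}\|s\|_{\ell^6}.
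\]
Also $\|r\|_\ul^2\le C\|s\|^2_{\ell^\infty}\le C\|s\|_{\ell^2}\|s\|_{\ell^6}$. We conclude by \eqref{Phisup}.
\end{proof}

\section{Control of the Hydrodynamic Part.}

In this section, and in Lemmas \ref{energy} and \ref{sup}, $f$ is a solution on $[0,T]$ with the regularity given by Lemma \ref{local}. We assume that, for a small constant $\delta$,
\begin{equation}\label{apriori}
\ninf{u(t)}+\cE(f(t))^{1/2}\le\delta,\qquad 0\le t\le T .
\end{equation}
Then \eqref{near} holds, and $\Phi$, $n$, $1/n$ are bounded together with their $x$-derivatives. We define $h$ by
\[
f=nM+\sqrt{nM}\,h .
\]
Since $\cT(nM)=-\Phi_t\,nM$, where $\Phi_t=\partial_t\Phi$, equation \eqref{VB} becomes
\begin{equation}\label{h}
\cT h+nLh=\Phi_t\Big(\sqrt{nM}+\frac h2\Big)+\sqrt n\,\Gamma(h,h).
\end{equation}
We write
\[
Ph=\sqrt{nM}\Big(a+b\cdot v+c\,\frac{|v|^2-3}2\Big),\qquad \alpha=a-c\Big(\frac32+\Phi\Big).
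\]
The coefficient $a$ is $\rho/n-1$, as in Section 2, and the mass current is $nb$. From $h=\sqrt{\br/n}\,u+(\br-n)\sqrt{M/n}$ we get
\begin{equation}\label{hu}
\ninf h\le C\ninf u,\qquad \ninf u\le C\big(\ninf h+\|\Phi-\bar\Phi\|_\infty\big).
\end{equation}
By orthogonality and Theorem \ref{coer},
\begin{equation}\label{h2}
\|h\|^2=\int na^2dx+\iint\frac{(f-\rho M)^2}{nM}\,dxdv\le C\cE .
\end{equation}
The continuity equation gives $\Phi_t=-\int\nabla U(x-x')\cdot n'b'\,dx'$, so that
\begin{equation}\label{Phit}
\|\Phi_t\|\le C\|h\|,\qquad \|\Phi_t\|_\infty\le C\|h\|_\ul .
\end{equation}
The dissipation is
\[
\cD=\|(I-P)h\|_\nu^2+[\alpha]^2+[b]^2+[c]^2 .
\]

\begin{lemma}\label{prod}
For every function $p(x)$ we have $\|ph\|_\nu\le C\|p\|_{L^2\cap L^\infty}\sqrt\cD$. In particular,
\[
\|h\|_\ul\le C\sqrt\cD,\qquad \big\|\,|h|_2^2\,\big\|+\|\Phi_th\|+\|\nu^{-1/2}\Gamma(h,h)\|\le C\delta\sqrt\cD .
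\]
\end{lemma}

\begin{proof}
We have $|h|_\nu\le C(|\alpha|+|b|+|c|)+|(I-P)h|_\nu$. By \eqref{split}, the right hand side is the sum of a function with $L^6$ norm at most $C\sqrt\cD$ and one with $L^2$ norm at most $C\sqrt\cD$. We multiply them by $p\in L^3$ and $p\in L^\infty$ respectively.

For the consequences, take for $p$ the indicator of a unit ball, then $|h|_2$, then $\Phi_t$. The last two have norm at most $C\delta$ in $L^2\cap L^\infty$, by \eqref{hu}--\eqref{Phit}. For the term with $\Gamma$ we use \eqref{gamma}.
\end{proof}

Neither $\|\Phi_t\|$ nor $\|b\cdot\nabla\Phi\|$ is bounded by $\sqrt\cD$, because the crystal can move rigidly without dissipation. Their sum is.

\begin{lemma}\label{comm}
We have $\|\Phi_t+b\cdot\nabla\Phi\|\le C\big([b]+\delta\sqrt\cD\big)$.
\end{lemma}

\begin{proof}
Since $\nabla\Phi=\nabla U*(n+na)$,
\[
\Phi_t+b\cdot\nabla\Phi=\int\nabla U(x-x')\cdot b_{xx'}\,n(x')\,dx'+b\cdot\nabla U*(na).
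\]
Apply \eqref{diff} to the first term, and Lemma \ref{prod} with $p=\nabla U*(na)$ to the second.
\end{proof}

\begin{theorem}\label{hydro}
There is a function $\cG(t)$ with $|\cG|\le C\|h\|^2$ such that
\[
\frac{d\cG}{dt}+\kappa\big([\alpha]^2+[b]^2+[c]^2\big)\le C\|(I-P)h\|^2+C\delta^2\cD .
\]
\end{theorem}

\begin{proof}
Put $\cN=\|(I-P)h\|+\delta\sqrt\cD$. We write $\equiv$ for equality up to terms whose $H^{-1}$ norm is at most $C\cN$. Let $\varphi=h/\sqrt{nM}$ and $\psi=(I-P)h/\sqrt{nM}$, so that
\[
\varphi=\alpha+b\cdot v+c\Big(\frac{|v|^2}2+\Phi\Big)+\psi .
\]
Equation \eqref{h} reads
\begin{align*}
&\partial_ta+v\cdot\partial_tb+\frac{|v|^2-3}2\,\partial_tc+v\cdot\nabla\alpha+v\otimes v:\nabla b+\Big(\frac{|v|^2}2+\Phi\Big)v\cdot\nabla c\\
&\qquad-(\Phi_t+b\cdot\nabla\Phi)+\cT\psi=\Phi_t\varphi+M^{-1/2}\big(\Gamma(h,h)-\sqrt n\,Lh\big).
\end{align*}
We integrate against $p(v)M$, where $p$ is a polynomial. By Lemma \ref{prod} the right hand side gives a term $\equiv0$. Moreover,
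\[
\int p\,\cT\psi\,M=\partial_t\int p\psi M+\dv\int pv\psi M+\nabla\Phi\cdot\int(\nabla p-vp)\psi M\equiv\partial_t\int p\psi M .
\]
Set $q=\int v(|v|^2-5)\psi M\,dv$ and $\Pi=\int(v\otimes v-\frac13|v|^2I)\psi M\,dv$. The thirteen moment equations are
\begin{align}
\partial_ta+\dv b&\equiv\Phi_t+b\cdot\nabla\Phi,\label{m1}\\
\partial_tb+\nabla\alpha+(\tfrac52+\Phi)\nabla c&\equiv0,\label{m2}\\
\partial_tc+\tfrac23\dv b&\equiv0,\label{m3}\\
\partial_t\Pi+\nabla b+\nabla b^T-\tfrac23(\dv b)I&\equiv0,\label{m4}\\
\partial_tq+5\nabla c&\equiv0 .\label{m5}
\end{align}
We have $\partial_t\alpha=\partial_ta-(\frac32+\Phi)\partial_tc-c\,\Phi_t$, and $c\,\Phi_t\equiv0$ by Lemma \ref{prod}. Multiplication by $\Phi$ is bounded on $H^{-1}$. Hence \eqref{m1}--\eqref{m3} and Lemma \ref{comm} give
\begin{equation}\label{time}
\|\partial_t\alpha\|_{H^{-1}}+\|\partial_tc\|_{H^{-1}}\le C([b]+\cN),\qquad \|\partial_tb\|_{H^{-1}}\le C([\alpha]+[c]+\cN).
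\end{equation}

Let $\Theta=\nabla(1-\Delta)^{-1}$. Then $\|\Theta p\|_{H^1}=[p]$, $(\nabla p,\Theta p)=[p]^2$ and $\|\Theta p\|\le\|p\|_{H^{-1}}$. In Fourier variables one checks that $(\nabla b+\nabla b^T-\frac23(\dv b)I,\Theta b)\ge[b]^2$. We test \eqref{m5}, \eqref{m4} and \eqref{m2} with $\Theta c$, $\Theta b$ and $\Theta\alpha$. Using \eqref{time} and $\|q\|+\|\Pi\|\le C\cN$, we find
\begin{align*}
\frac d{dt}(q,\Theta c)+5[c]^2&\le C\cN([b]+[c]+\cN),\\
\frac d{dt}(\Pi,\Theta b)+[b]^2&\le C\cN([\alpha]+[b]+[c]+\cN),\\
\frac d{dt}(b,\Theta\alpha)+[\alpha]^2&\le C([c]+\cN)[\alpha]+C[b]([b]+\cN).
\end{align*}
In the last line we used $|(b,\Theta\partial_t\alpha)|\le[b]\,\|\partial_t\alpha\|_{H^{-1}}$. The theorem follows with $\cG=(q,\Theta c)+(\Pi,\Theta b)+\eta(b,\Theta\alpha)$ and $\eta$ small.
\end{proof}

\section{Energy Estimates and Convergence.}

With $g=\rho-\br$, we define the energy
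\[
E=\frac12\|h\|^2-W,\qquad W=\frac12(g,U*g)+\int\big(n-\br+\br\,U*g\big)dx .
\]
The last integrand is quadratic in $U*g$, because $n=\br e^{-U*g}$.

\begin{lemma}\label{energy}
We have $\kappa\cE\le E\le C\cE$ and
\[
\frac{dE}{dt}+\kappa\|(I-P)h\|_\nu^2\le C\delta\cD .
\]
\end{lemma}

\begin{proof}
Since $\log(\rho/n)=\log(\rho/\br)+U*g$,
\[
\cF(\rho)+W=\int\Big(\rho\log\frac\rho n-\rho+n\Big)dx=\int n\big((1+a)\log(1+a)-a\big)dx .
\]
Together with \eqref{h2}, this gives
\[
E=\cF(\rho)+\frac12\iint\frac{(f-\rho M)^2}{nM}\,dxdv+O\big(\|a\|_\infty\|a\|^2\big).
\]
The first claim follows from Theorem \ref{coer}.

Next, $dW/dt=\int(\rho-n)\Phi_t=\int na\,\Phi_t$. We multiply \eqref{h} by $h$ and integrate. The term $\Phi_t\sqrt{nM}$ produces exactly $dW/dt$, so that
\[
\frac{dE}{dt}+(nLh,h)=\frac12\int\Phi_t|h|_2^2\,dx+\big(\sqrt n\,\Gamma(h,h),(I-P)h\big).
\]
By Lemma \ref{prod} the last term is at most $C\delta\cD$. By Lemmas \ref{prod} and \ref{comm},
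\[
\int\Phi_t|h|_2^2\,dx=-\int b\cdot\nabla\Phi\,|Ph|_2^2\,dx+O(\delta\cD).
\]

The remaining integral is cubic in the hydrodynamic fields and contains no derivative of them. However,
\[
|Ph|_2^2=e^{\bar\mu-\Phi}\Big(\big(\alpha+c(\tfrac32+\Phi)\big)^2+|b|^2+\tfrac32c^2\Big).
\]
So the integral is a finite sum of terms $\int p\,\partial_jG\,dx$. Here $G$ is a smooth function of $\Phi$, and $p=p_1p_2p_3$ with each $p_l$ one of $\alpha$, $c$ and the components of $b$.

Let $\chi$ be an even mollifier supported in the unit ball. Since $\int\chi=1$ and $\int\partial_j\chi=0$,
\[
\Big|\int p\,\partial_jG\Big|=\Big|\int(p-\chi*p)\,\partial_jG-\int G\;\partial_j\chi*p\Big|\le C\|G\|_{W^{1,\infty}}\iint_{|x-x'|\le1}|p_{xx'}|\,dxdx' .
\]
Now
\[
|p_{xx'}|\le C\big(|h|_2^2(x)+|h|_2^2(x')\big)\sum_l|(p_l)_{xx'}| .
\]
By \eqref{diff} and Lemma \ref{prod}, the double integral is at most $C\delta\cD$. We conclude by the coercivity of $L$.
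\end{proof}

For the pointwise estimate we need to know that trajectories focus only at exceptional times, as in \cite{Kim}. The next lemma gives this uniformly in the time dependent force.

\begin{lemma}\label{jacobi}
Given $T_0,C_2,\theta>0$ there is $\eta>0$ with the following property. Let $S(s)$ be a measurable symmetric $3\times3$ matrix with $|S|\le C_2$, and let $J''=-SJ$, $J(0)=0$, $J'(0)=I$. Then the set $\{s\in[0,T_0]:|\det J(s)|\le\eta\}$ has measure at most $\theta$.
\end{lemma}

\begin{proof}
The matrix $J$ is $C^1$, and $J^TJ'$ is symmetric because its antisymmetric part is constant. Suppose that $\ker J(s_0)$ has dimension $m\ge1$. Then $J'(s_0)$ maps this kernel into the orthogonal complement of the range of $J(s_0)$. It does so injectively, by uniqueness for the differential equation. Therefore $\det J(s)=(s-s_0)^m(c_0+o(1))$ with $c_0\ne0$, and $\det J$ has finitely many zeros in $[0,T_0]$.

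If the lemma were false, there would be matrices $S_j$ for which $\{|\det J_j|\le1/j\}$ has measure larger than $\theta$. Along a subsequence $S_j\to S$ weakly-$*$ in $L^\infty$, and $J_j$ converges uniformly to the corresponding $J$. Then $\det J$ would vanish on a set of measure at least $\theta$, a contradiction.
\end{proof}

\begin{lemma}\label{sup}
There is $\lambda_0>0$ such that $\ninf{h(t)}\le CZ(t)$, where
\[
Z(t)=e^{-\lambda_0t}\ninf{h(0)}+\int_0^te^{-\lambda_0(t-s)}\|h(s)\|_\ul\,ds .
\]
\end{lemma}

\begin{proof}
Let $\varpi=(2+\|\bar\Phi\|_\infty+\Phi+|v|^2/2)^{\gamma/2}$. This weight is comparable to $\langle v\rangle^\gamma$, and $|\cT\varpi|\le C|\Phi_t|\varpi$. By \eqref{h}, \eqref{gamma} and \eqref{Phit}, the function $H=\varpi h$ satisfies
\[
|\cT H+n\nu H|\le C\int k_\gamma(v,v')|H(t,x,v')|\,dv'+C\|h\|_\ul+C\delta\nu\|H\|_\infty .
\]
Choose $\lambda_0$ with $n\nu\ge4\lambda_0$, and put $Y(t)=\sup_{s\le t}e^{-\lambda_0(t-s)}\|H(s)\|_\infty$. Both $e^{\lambda_0t}Y$ and $e^{\lambda_0t}Z$ are non decreasing.

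Let $(x_s,v_s)$ be the characteristic through $(x,v)$ at time $t$. Along it, $\int_0^t\nu\exp(-\frac34\int_s^tn\nu)\,ds\le C$. Duhamel's formula therefore gives
\[
|H(t,x,v)|\le CZ(t)+C\delta Y(t)+C\int_0^te^{-4\lambda_0(t-s)}\int k_\gamma(v_s,v')|H(s,x_s,v')|\,dv'ds .
\]
We insert this inequality into itself. Let $(x'_{s'},v'_{s'})$ be the characteristic through $(x_s,v')$ at time $s$. Then $|H(t,x,v)|\le CZ(t)+C\delta Y(t)+CI$, with
\[
I=\int_0^t\!\!\int_0^se^{-4\lambda_0(t-s')}\iint k_\gamma(v_s,v')\,k_\gamma(v'_{s'},v'')\,|H(s',x'_{s'},v'')|\,dv''dv'ds'ds .
\]

Fix $\theta>0$. For $T_0$ large, the region $t-s'>T_0$ contributes at most $\theta Y(t)$. Next, let $k^N=\min(k_\gamma,N)\mathbf 1_{\{|v|\le N,\,|v'|\le2N\}}$. By \eqref{kernel}, $\sup_v\int(k_\gamma-k^N)dv'\to0$ as $N\to\infty$. So for $N$ large we may replace both kernels by $k^N$, with an error at most $\theta Y(t)$. What remains is bounded by
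\[
N^2\iint_{(t-T_0)_+\le s'\le s\le t}\int_{|v'|\le2N}G(s',x'_{s'})\,dv'ds'ds,\qquad G(s',z)=\int_{|v''|\le2N}|H(s',z,v'')|\,dv'' .
\]

The matrix $-\partial x'_{s'}/\partial v'$, as a function of $s-s'$, satisfies the hypotheses of Lemma \ref{jacobi} with $S=\nabla^2\Phi$. Hence there is $\eta>0$ such that the region where its determinant is at most $\eta$ in modulus contributes at most $\theta Y(t)$.

On the complement, fix $s$ and $s'$. The first and second derivatives of $v'\mapsto x'_{s'}$ are bounded in terms of $T_0$. So this map is injective on a ball of fixed radius around each point where the determinant exceeds $\eta$ in modulus. A bounded number of such balls covers these points, and the image lies in a ball of bounded radius. Changing variables, we bound the $v'$ integral by $C_\theta\|h(s')\|_\ul$.

Altogether,
\[
\|H(t)\|_\infty\le C_\theta Z(t)+C(\delta+\theta)Y(t),
\]
where $C$ does not depend on $\theta$. We choose $\theta$ and $\delta$ with $C(\delta+\theta)\le\frac12$. Multiplying by $e^{\lambda_0t}$ and taking the supremum in time, we get $Y\le2C_\theta Z$.
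\end{proof}

The local theory is of standard type (compare \cite{EGM2}). We include it because the existence time must not depend on $\|u_0\|$ or on $\nabla u_0$. Here $\nabla=\nabla_{x,v}$ when it acts on $u$.

\begin{lemma}\label{local}
There are $\delta_1,t_0,C_0>0$ with the following property. If $f_0\ge0$, $u_0\in L^2$, $\nabla u_0\in L^\infty_\gamma$ and $\ninf{u_0}\le\delta_1$, then \eqref{VB} has a unique solution on $[0,t_0]$. It satisfies $f\ge0$, $\ninf{u(t)}\le C_0\ninf{u_0}$, and
\[
u\in C([0,t_0];L^2),\qquad \int_0^{t_0}\|u\|_\nu^2\,dt<\infty,\qquad \sup_{t\le t_0}\ninf{\nabla u(t)}<\infty .
\]
\end{lemma}

\begin{proof}
Start from $f^0=\br M$ and solve
\[
\cT^kf^{k+1}=Q^+(f^k,f^k)-Q^-(f^k,f^{k+1}),\qquad f^{k+1}(0)=f_0 ,
\]
where $\cT^k$ contains the potential $\Phi^k$ of $f^k$. All the iterates are non negative. With $\Psi^k=\Phi^k-\bar\Phi$, the scheme reads
\begin{equation}\label{iter}
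(\cT^k+\sigma^k)u^{k+1}=\br Ku^k-\sqrt{\br M}\,v\cdot\nabla\Psi^k+\sqrt\br\,\Gamma^+(u^k,u^k),
\end{equation}
where $\sigma^k=\br\nu+\frac12v\cdot\nabla\Psi^k+\sqrt\br\,\Gamma^-(u^k,1)$. Each derivative of $\Psi^k$ is bounded by $C\ninf{u^k}$ in $L^\infty$ and by $C\|u^k\|$ in $L^2$. Hence $\sigma^k\ge\kappa\nu$ while $\ninf{u^k}$ is small.

Over a unit time, $\langle v\rangle$ changes by a bounded factor along characteristics. So, for $t\le1$, a solution of $(\cT^k+\sigma^k)z=S_1+\nu S_2$ satisfies
\begin{align*}
\ninf{z(t)}&\le C\Big(\ninf{z(0)}+\int_0^t\ninf{S_1}+\sup_{[0,t]}\ninf{S_2}\Big),\\
\|z(t)\|^2+\int_0^t\|z\|_\nu^2&\le C\Big(\|z(0)\|^2+\int_0^t\big(\|S_1\|^2+\|S_2\|_\nu^2\big)\Big).
\end{align*}
We put the linear terms of \eqref{iter} in $S_1$ and the quadratic one in $\nu S_2$. For small $t_0$ and $\delta_1$, induction and Lemma \ref{coll} give $\ninf{u^k}\le C_0\ninf{u_0}$ and uniform bounds for the two $L^2$ quantities.

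Now differentiate \eqref{iter}. The commutator with $\cT^k$ is bounded by $C|\nabla u^{k+1}|$. A $v$-derivative of $\Gamma^\pm$ obeys Leibniz' rule, up to a term in which $\sqrt{M(v_1)}$ is replaced by its derivative. That term satisfies the second bound in \eqref{gamma} as well. It follows that $\ninf{\nu^{-1}[\nabla_v,K]u}\le C\ninf u$. With $m_k=\sup_{t\le t_0}\ninf{\nabla u^k}$ we obtain
\[
m_{k+1}\le C\big(\ninf{\nabla u_0}+\delta_1\big)+C(t_0+\delta_1)(m_k+m_{k+1}).
\]
So the $m_k$ are bounded.

The equation for $u^{k+1}-u^k$ contains the extra source $\nabla(\Psi^k-\Psi^{k-1})\cdot\nabla_vu^k$, which we put in $S_1$. For $\epsilon_k=\ninf{u^k-u^{k-1}}$ we get
\[
\epsilon_{k+1}(t)\le C(1+m_k)\int_0^t\epsilon_k+C\delta_1\sup_{[0,t]}\epsilon_k .
\]
This is a contraction in the norm $\sup_te^{-\mu t}\epsilon_k(t)$ for $\mu$ large. The limit is a solution and inherits the bounds. Its continuity in $L^2$ follows from the linear equation it solves.

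Any other solution satisfies $\|u(t)\|_{\infty,\gamma-1}\le C\ninf{u_0}+O(t)$, so it is small in $L^\infty_{\gamma-1}$ for a short time. The difference estimate with $\gamma-1$ in place of $\gamma$ uses only the gradient of the solution we constructed. It shows that the two solutions agree for a short time, and by repetition on $[0,t_0]$.
\end{proof}

This regularity justifies the computations above. Indeed, $h$ has the same $L^2$ properties as $u$, the transport field is Lipschitz and divergence free, and the moments of $h$ have time derivatives in $L^2_tH^{-1}$.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Suppose that \eqref{apriori} holds on $[0,T]$. We add the inequality of Lemma \ref{energy} to that of Theorem \ref{hydro} multiplied by a small constant $\eta$. By \eqref{h2}, $E+\eta\cG$ is comparable to $\cE$. For $\delta$ small, and now fixed, we get
\[
\frac d{dt}(E+\eta\cG)+\kappa\cD\le0 .
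\]
Hence
\begin{equation}\label{final}
\sup_{t\le T}\cE(f(t))+\int_0^T\cD\,dt\le C\e^2 .
\end{equation}
Since $\|h\|_\ul\le\|h\|\le C\e$, Lemma \ref{sup} gives $\ninf h\le C\e$. By \eqref{hu} and Theorem \ref{coer},
\[
\ninf{u(t)}+\cE(f(t))^{1/2}\le C_1\e,\qquad t\le T,
\]
with $C_1\ge1$ independent of $T$.

Choose $\e_0$ such that $C_1\e_0\le\delta_1$ and $(C_0+1)C_1\e_0\le\delta/2$. Lemma \ref{local} extends the solution to $[T,T+t_0]$, with $\ninf u\le C_0C_1\e$ there. The function $\cE(f(t))$ is continuous, because $u$ is continuous in $L^2$. By continuity, \eqref{apriori} and its improvement hold up to $T+t_0$. Starting from $T=0$ and iterating, we obtain the first part of the theorem, and \eqref{final} with $T=\infty$.

We turn to the second part. By Lemma \ref{prod} and \eqref{final}, the function $t\mapsto\|h(t)\|_\ul$ has norm at most $C\e$ in $L^2(\R_+)$. Lemma \ref{sup} then implies
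\begin{equation}\label{hdecay}
\int_0^\infty\ninf{h(t)}^2\,dt\le C\e^2,\qquad \lim_{t\to\infty}\ninf{h(t)}=0 .
\end{equation}
Theorem \ref{rigid} applies at every time and gives $\|\Phi-\bar\Phi\|_\infty^4\le C\cE\cD$. Therefore
\[
\int_0^\infty\|\Phi(t)-\bar\Phi\|_\infty^4\,dt\le C\e^4 .
\]
By \eqref{Phit}, $\|\Phi(t)-\bar\Phi\|_\infty$ is a Lipschitz function of $t$, so it tends to zero. Together with \eqref{hdecay}, \eqref{hu} and the bound $\ninf h\le C\e$, this proves \eqref{decay}. \qed

\section{Stable Crystals at Low Temperature.}

Let $V\in C_c^\infty(\R^3)$ be even and let $\Lambda$ be a lattice. At zero temperature we place a unit mass at each site. It generates the potential
\[
\Phi_0(x)=\sum_{R\in\Lambda}V(x-R).
\]
Suppose that the masses change by $\sm_R$ and the sites move by $\su_R$. Then the second variation of the energy is
\[
\cB_0(\sm,\su)=\sum_{R,R'}\Big(V\sm_R\sm_{R'}+2\sm_R\nabla V\cdot\su_{RR'}+\tfrac12\nabla^2V[\su_{RR'},\su_{RR'}]\Big).
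\]
Here $\su_{RR'}=\su_R-\su_{R'}$, and $V$ and its derivatives are evaluated at $R-R'$. We put $\|D\su\|^2=\sum_{R,i}|\su_{R+e_i}-\su_R|^2$. In this section the constants do not depend on $\beta$.

\begin{theorem}\label{lowT}
Assume that, for some $\kappa>0$,
\begin{align}
\Phi_0(x)-\Phi_0(0)&\ge\kappa|x|^2&&\text{for }x\in\cC,\label{Z1}\\
\cB_0(\sm,\su)&\ge\kappa\big(\|\sm\|_{\ell^2}^2+\|D\su\|^2\big)&&\text{for }\sm,\su\in\ell^2 .\label{Z2}
\end{align}
Then, for all large $\beta$, the potential $U=\beta V$ has a stable $\Lambda$-periodic crystal.
\end{theorem}

\begin{proof}
We first construct the crystal. Let $\mathcal K$ be the compact convex set of even probability measures $\sigma$ on $\R^3/\Lambda$ with $\int_\cC|x|^2d\sigma\le\e_2$. For $\sigma\in\mathcal K$, the function $V*\sigma$ is even and periodic, and it is within $C\sqrt{\e_2}$ of $\Phi_0$ in $C^2$. Its gradient vanishes at the origin. So, for $\e_2$ small, \eqref{Z1} gives
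\[
\tfrac\kappa2|x|^2\le V*\sigma(x)-V*\sigma(0)\le C|x|^2\qquad\text{on }\cC .
\]
The normalized density proportional to $e^{-\beta V*\sigma}$ is then at most $C\beta^{3/2}e^{-\kappa\beta|x|^2/2}$ on $\cC$. For large $\beta$ it belongs to $\mathcal K$. Schauder's theorem gives a fixed point $\br$, which solves \eqref{EL} and satisfies
\begin{equation}\label{gauss}
\int_\cC\br=1,\qquad \br(x)\le C\beta^{3/2}e^{-\kappa\beta|x|^2/2}\quad\text{on }\cC .
\end{equation}
It has a strict maximum at the origin, so it is not constant in any direction. Hence it is a crystal.

Next we decompose a given $g\in L^2$. Let $\chi$ be a mollification of the indicator of $\cC$, at a small fixed scale. For $\su\in\ell^2$ put $w=\sum_R\su_R\chi(x-R)$. Then $w=\su_R$ near $R$, and $\|\nabla w\|_{H^3}\le C\|D\su\|$. Integrating by parts and using \eqref{gauss}, we see that the map
\[
\su\mapsto\Big(\int_{R+\cC}(x-R)\dv(\br w)\,dx\Big)_{R\in\Lambda}
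\]
is $-I+o(1)$ in operator norm on $\ell^2$, as $\beta\to\infty$. We can therefore choose $\su$ so that $r=g+\dv(\br w)$ satisfies $\int_{R+\cC}(x-R)\,r\,dx=0$ for every $R$. Set
\[
\sm_R=\int_{R+\cC}r,\qquad N_R^2=\int_{R+\cC}\frac{r^2}\br,\qquad N^2=\sum_RN_R^2,\qquad S^2=\|\sm\|_{\ell^2}^2+\|D\su\|^2 .
\]
By Taylor's formula, the Cauchy--Schwarz inequality and \eqref{gauss}, every smooth function $p$ satisfies
\[
\Big|\int_{R+\cC}p\,r-p(R)\sm_R\Big|\le\frac C\beta\|p\|_{C^2}N_R,\qquad
\Big|\int_{R+\cC}p\,\br-p(R)\Big|\le\frac C{\sqrt\beta}\|p\|_{C^1}.
\]

We apply these estimates, in each variable, to the three double integrals in \eqref{B}. Only pairs of cells at bounded distance contribute. On such a pair, $w_{xx'}$ and its derivatives are bounded by a local sum of the differences $|\su_{R+e_i}-\su_R|$. The double integrals therefore add up to
\[
\beta\cB_0(\sm,\su)+O\big(NS+\beta^{-1}N^2+\beta^{1/2}S^2\big).
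\]
The single integral in \eqref{B} equals $N^2+O(NS+S^2)$. By \eqref{Z2}, for $\beta$ large,
\[
(g,Ag)=\cB(w,r)\ge\tfrac12N^2+\tfrac12\kappa\beta S^2 .
\]
Since $\|r\|^2\le N^2\max\br$, this proves \eqref{S} with a constant $\lambda$ depending on $\beta$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{example}.}
Let $\Lambda$ be the face-centred cubic lattice whose twelve nearest neighbour vectors $e$ are the permutations of $(\pm1,\pm1,0)/\sqrt2$. The next neighbours are at distance $\sqrt2$, and $|x|\le1/\sqrt2$ on $\cC$.

For small $\eta>0$ take $V(x)=V_0(|x|)$, with $V_0$ smooth and non increasing, such that:
\begin{itemize}
\item $V_0=1$ on $[0,\frac34]$ and $V_0=0$ on $[\frac43,\infty)$;
\item $V_0(s)\ge\frac12(1+\eta-s)^2$ on $[0,1]$, with equality near $s=1$;
\item $V_0$ is convex on $[1,\infty)$.
\end{itemize}
Then $V_0(1)=\eta^2/2$, $V_0'(1)=-\eta$, $V_0''(1)=1$, and
\[
V_0(s)\ge V_0(1)-\eta(s-1)+\tfrac12(1-s)_+^2\qquad\text{for all }s\ge0 .
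\]

Let $x\in\cC$. Then $V(x)=V(0)$, and $\sum_e(|x-e|-1)\le\frac12\sum_e(|x-e|^2-1)=6|x|^2$. Some $e$ satisfies $e\cdot x\ge|x|/\sqrt2$, and for this $e$
\[
1-|x-e|\ge e\cdot x-\tfrac12|x|^2\ge\frac{|x|}{2\sqrt2}.
\]
The more distant sites contribute non negative terms which vanish at $x=0$. Hence $\Phi_0(x)-\Phi_0(0)\ge(\frac1{16}-6\eta)|x|^2$, which is \eqref{Z1}.

For \eqref{Z2}, we have
\[
\cB_0(\sm,\su)=\|\sm\|_{\ell^2}^2+\frac12\sum_{R,e}\big(e\cdot(\su_{R+e}-\su_R)\big)^2+O(\eta)\big(\|\sm\|_{\ell^2}^2+\|D\su\|^2\big).
\]
It remains to show that the sum controls $\|D\su\|^2$, with a constant independent of $\eta$. Choose the basis so that $0,e_1,e_2,e_3$ are the vertices of a regular tetrahedron. Then the $e_i$ and the $e_i-e_j$ are nearest neighbour vectors.

In Fourier variables put $a_i=e_i\cdot\hat\su(k)$ and $z_i=e^{{\rm i}k\cdot e_i}-1$. The symbol of the sum dominates
\[
m^2=\sum_i|a_iz_i|^2+\sum_{i<j}|(a_i-a_j)(z_i-z_j)|^2 .
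\]
The two numbers $a_iz_j$ and $a_jz_i$ have sum $a_iz_i+a_jz_j-(a_i-a_j)(z_i-z_j)$, which is $O(m)$. Their product is $(a_iz_i)(a_jz_j)$, which is $O(m^2)$. So both are $O(m)$, and $|\hat\su|^2\sum_j|z_j|^2\le Cm^2$. Thus \eqref{Z2} holds for small $\eta$, and Theorem \ref{lowT} applies. \qed

\end{document}
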